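\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\la}{\lambda}
\newcommand{\fS}{\mathfrak S}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{Almost all Kronecker coefficients are positive}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the triples of partitions of $n$ with at most $L$ rows. We prove that the proportion of triples with vanishing Kronecker coefficient tends to zero as $n$ and $L$ tend to infinity, at any relative rates. For large $n$ there are no exceptions at all among diagrams with at most $n^{0.501}$ rows and columns, and there we estimate the coefficient. This proves a conjecture of Pak and Panova on square diagrams.

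The proof combines a recursion coming from the Jucys--Murphy elements, the Okounkov--Olshanski formula, and multiplication in a branching algebra.
\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

For a partition $\la$ of $n$, the corresponding complex irreducible representation (irrep.) of the symmetric group $\fS_n$ will be written $[\la]$, and its dimension $f^\la$. The \emph{Kronecker coefficients} are the numbers
\[
  g(\la,\mu,\nu):=\dim\bigl([\la]\otimes[\mu]\otimes[\nu]\bigr)^{\fS_n}.
\]
They are also branching multiplicities, namely for the embedding of $\GL(V)\times\GL(W)$ in $\GL(V\otimes W)$.

Deciding whether one of them is nonzero is NP-hard \cite{IMW}, and positivity has mostly been established for special shapes. Examples are three equal self-conjugate diagrams \cite{BB}, and two equal rectangles together with a diagram having a long first row \cite{IP}. Saxl's conjecture (see \cite{PPV}), which concerns two equal staircases, was recently proved in \cite{OAI1}; see also \cite{OAI2,Sl}. The largest coefficient has size $\sqrt{n!}\,e^{-O(\sqrt n)}$ (see \cite{PPY}). For random shapes, Sellke \cite{Se} showed that a sufficiently large constant number of tensor factors produces every irrep.

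These results leave a basic question: \emph{Is a typical Kronecker coefficient nonzero?} Let $P(n,L)$ be the set of partitions of $n$ with at most $L$ rows. We know of no earlier answer for the uniform distribution, even in the unrestricted case $L=n$.

\begin{thm}\label{thm_main}
The proportion of triples $(\la,\mu,\nu)\in P(n,L)^3$ with $g(\la,\mu,\nu)=0$ tends to $0$ as $\min(n,L)\to\infty$.
\end{thm}

The proof is in Section \ref{sec_general}, and notation is fixed in Section \ref{sec_notation}. The argument rests on two statements that involve no randomness. The first is proved in Section \ref{sec_window}.

\begin{thm}\label{thm_window}
There is an $n_0$ with the following property. Let $n\ge n_0$, let $\la,\mu,\nu\vdash n$ each have at most $n^{0.501}$ rows and at most $n^{0.501}$ columns, and let $\theta\vdash n$ be arbitrary. Then the multiplicity of $[\theta]$ in $[\la]\otimes[\mu]\otimes[\nu]$ equals
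\[
  Z\cdot\frac{f^\la f^\mu f^\nu f^\theta}{n!},
  \qquad\text{where}\quad e^{-4n^{0.8}}\le Z\le e^{3n^{0.8}}.
\]
In particular, $g(\la,\mu,\nu)>0$.
\end{thm}

The second allows the rows to be arbitrarily long.

\begin{thm}\label{thm_long}
There is an $L_0$ with the following property. Let $L\ge L_0$ and $n\ge L^2$, and let $\la,\mu,\nu\in P(n,L)$ each have at most $n/L^{0.9999}$ columns. If $\mu=\nu$, or if $\nu_1-\nu_2\ge n/L^{1.0001}$, then $g(\la,\mu,\nu)>0$.
\end{thm}

We take our plan from the study of lowest $\mathfrak{sl}_2$-types by Lhou and Willenbring \cite{LW}. They settle a window of cases by computing characters, and reach the remaining cases by multiplying highest weight vectors in a branching algebra. Their window is a finite table. Ours is Theorem \ref{thm_window}, and multiplication carries it to Theorem \ref{thm_long}. Cutting Young diagrams for this purpose is also the method of \cite{LS} and \cite{IP}.

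Our window requires an estimate in place of a calculation. The character sum for $g(\la,\mu,\nu)$ has terms of both signs, and the identity term need not dominate. We therefore symmetrize one letter at a time and compare consecutive partial sums. This kind of induction is familiar from the theory of lattice gases (see \cite{SS}). The use of Jucys--Murphy elements to estimate characters goes back to Biane \cite{Bi}; for other bounds on these shapes see \cite{FS}.

In Section \ref{sec_equal} we deduce the conjecture of Pak and Panova \cite{PP} on three square diagrams. Section \ref{sec_view} returns to Sellke's problem and shows that three factors are enough.

\section{Notation and conventions}\label{sec_notation}

Representations are complex, and those of $\fS_n$ are taken to be unitary. We write $\widehat\chi_\la$ for the character of $[\la]$ divided by $f^\la$, and $(n)_k=n(n-1)\cdots(n-k+1)$. For $p\le n$, the subgroup $\fS_p$ permutes the letters $1,\dots,p$.

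A cycle type is recorded as the multiset $\rho$ of lengths of the nontrivial cycles, and $|\rho|$ is the sum of these lengths. We write $\rho+k$ and $\rho-k$ for the insertion and deletion of an entry $k$, with $\rho+1=\rho$. In this notation a permutation stands for its cycle type.

\subsection{The symmetric group}

We use the following standard facts (see \cite{OV}).
\begin{itemize}
\item The restriction of $[\la]$ to $\fS_s$ contains $[\alpha]$ exactly $f^{\la/\alpha}$ times, and this number is zero unless $\alpha\subseteq\la$.
\item The Jucys--Murphy element $X_{p+1}=\sum_{i\le p}(i,p+1)$ commutes with $\fS_p$. It is self-adjoint on $[\la]$, and its eigenvalues are contents of boxes of $\la$.
\item If $\alpha\vdash m$ is not a hook, then its character vanishes on the $m$-cycles.
\end{itemize}

\begin{lem}\label{lem_skew}
If $\la\vdash n$ has at most $B$ rows and columns, and $\alpha\vdash s\le n$, then
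\[
  \frac{f^{\la/\alpha}}{f^\la}\le\Bigl(\frac{4eB^2}{n}\Bigr)^{s}\frac{f^\alpha}{s!}.
\]
\end{lem}
\begin{proof}
Assume $\alpha\subseteq\la$, and let $\ell$ be the number of rows of $\la$. By \cite[Theorems 8.1 and 11.1]{OO},
\[
  \frac{f^{\la/\alpha}}{f^\la}=\frac1{(n)_s}\sum_T\prod_{u\in\alpha}\bigl(\la_{T(u)}-c(u)\bigr).
\]
Here $c(u)$ is the content, and $T$ runs over the reverse semistandard tableaux of shape $\alpha$ with entries at most $\ell$. Each factor has absolute value at most $2B$. The number of tableaux is $\frac{f^\alpha}{s!}\prod_u(\ell+c(u))\le(2B)^sf^\alpha/s!$. Finally, $(n)_s\ge(n/e)^s$.
\end{proof}

\subsection{A branching algebra}

Let $V=\bbC^L$. Schur--Weyl duality gives
\[
  \Sym(V\otimes V\otimes V)\cong\bigoplus g(\la,\mu,\nu)\,V_\la\otimes V_\mu\otimes V_\nu
\]
as a representation of $\GL(V)^3$, where the partitions have at most $L$ rows. The highest weight vectors span a subalgebra $\mathcal B$, graded by the triples $(\la,\mu,\nu)$. The next statement is the well-known semigroup property (see \cite{CHM}, and compare \cite{LW}).

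\begin{prop}\label{prop_branch}
Suppose that the columns of each of $\la,\mu,\nu$ are distributed into $q$ groups, forming diagrams $\la^{(i)},\mu^{(i)},\nu^{(i)}$ of the same size for each $i$. If $g(\la^{(i)},\mu^{(i)},\nu^{(i)})>0$ for all $i$, then $g(\la,\mu,\nu)>0$.
\end{prop}
\begin{proof}
As weights, $\la=\sum_i\la^{(i)}$, and similarly for $\mu$ and $\nu$. The algebra $\mathcal B$ lies in a polynomial ring. So a product of nonzero elements of the $q$ graded components is a nonzero element of weight $(\la,\mu,\nu)$.
\end{proof}

\section{Diagrams in a nearly square box}\label{sec_window}

In this section $n$ exceeds a suitable absolute constant, and $B=n^{0.501}$. The partitions $\la,\mu,\nu\vdash n$ have at most $B$ rows and columns.

\subsection{Probes}

We need a family of traces that contains the character values and is stable under a recursion. A \emph{probe} for $\la$ is a quadruple $x=(d,U,m,\rho)$ such that
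\begin{itemize}
\item $0\le d\le n$, and $U$ is an operator of norm at most $1$ on $[\la]$ that commutes with $\fS_{n-d}$;
\item $m\ge1$, with $m=1$ if $d=0$;
\item $\rho$ is a cycle type, and $h(x):=m-1+|\rho|\le n-d$.
\end{itemize}
Choose $\sigma\in\fS_{n-d+1}$ in which the \emph{marked letter} $n-d+1$ lies on a cycle of length $m$ and the other cycles have type $\rho$. If $d=0$ there is no marked letter, and $\sigma\in\fS_n$. Define
\[
  F(x):=\tr(U\sigma)/f^\la .
\]
Any two choices of $\sigma$ are conjugate under $\fS_{n-d}$, so $F(x)$ is well defined. Clearly $|F(x)|\le1$. Also $F(0,1,1,\rho)=\widehat\chi_\la(\rho)$.

Put $\|x\|:=d+h(x)$. Let $s(x)$ be the number of letters moved by $\sigma$. Let $r(x)=d$ if $m=1$, and $r(x)=d-1$ if $m\ge2$. In both cases
\[
  \|x\|=r(x)+s(x).
\]
If $\|x\|+|\tau|\le n$, then $x+\tau$ denotes the probe obtained by inserting the cycles of $\tau$ into $\rho$.

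\begin{lem}\label{lem_moves}
Let $x=(d,U,m,\rho)$ be a probe.
\begin{enumerate}
\item If $m=1$ and $a\in\rho$, then $\tilde x=(d+1,U,a,\rho-a)$ is a probe, and $F(\tilde x+\tau)=F(x+\tau)$ whenever $x+\tau$ is defined. Moreover $h(\tilde x)<h(x)$, $\|\tilde x\|=\|x\|$ and $r(\tilde x)=r(x)$.
\item If $m\ge2B$, then $F(x)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), choose $\sigma$ so that $n-d$ lies on a cycle of length $a$, and regard $n-d$ as the marked letter.

For (2), average $\sigma$ under conjugation by the permutations of the $m-1$ unmarked letters of the marked cycle. This does not change $F(x)$. It replaces that cycle by the average of all $m$-cycles on the same letters. This average is central in the group algebra of a copy of $\fS_m$, and it annihilates every irrep.\ that is not a hook. A hook inside $\la$ has fewer than $2B$ boxes, so the average is zero on $[\la]$.
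\end{proof}

Fix $d\ge1$ and $U$, and abbreviate $(d,U,m,\rho)$ to $[m;\rho]$. Write $[m;\rho]'$ for the probe in which $U$ is replaced by $UX_{n-d+1}/B$. This operator again has norm at most $1$ and commutes with $\fS_{n-d}$.

\begin{lem}\label{lem_rec}
Let $x=[m+1;\rho]$ with $m\ge1$, and let $q=n-\|x\|+1$. Then
\begin{equation}\label{eq_rec}
  qF(x)=B\,F([m;\rho]')-\sum_{a\in\rho}a\,F([m+a;\rho-a])-\sum_{i=1}^{m-1}F([m-i;\rho+i]).
\end{equation}
\end{lem}
\begin{proof}
Let $\sigma$ represent $[m;\rho]$. Then $B\,F([m;\rho]')$ is the sum of $\tr(U\,(t,n-d+1)\,\sigma)/f^\la$ over the letters $t\le n-d$. Exactly $q$ of these letters are fixed by $\sigma$, and each of them lengthens the marked cycle by one. A letter on another cycle joins that cycle to the marked one. The $m-1$ unmarked letters of the marked cycle cut it in two, and each of the lengths $1,\dots,m-1$ occurs once for the marked part.
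\end{proof}

We write the right side of \eqref{eq_rec} as $\sum_y\gamma_yF(y)$. Each probe $y$ in this sum has $h(y)<h(x)$ and $\|y\|\le\|x\|$.

\subsection{Weights}

Set
\[
  S=n^{0.82},\quad H=n^{0.09},\quad A=n^{-0.179},\quad \beta=n^{-0.4},\quad \kappa=n^{-0.337},
\]
and $b(m)=\max(\beta^{m-1},A\kappa^{m-1})$. The first entry is the maximum for $m\le3$, and the second for $m\ge4$. We have
\begin{equation}\label{eq_b}
  \beta\,b(m)\le b(m+1)\le\kappa\,b(m),\qquad A\kappa^{m-1}\le b(m)\le\kappa^{m-1}.
\end{equation}
Since $n\beta^3=n^{-0.2}$ and $n\kappa^3=n^{-0.011}$, we also have
\begin{equation}\label{eq_sum}
  \sum_{k\ge2}(2n)^{k-1}b(k)^3\le3n^{-0.2},\qquad\sum_{k\ge2}(2n\kappa^3)^{k-1}\le\frac1{16}.
\end{equation}
Put $b(\rho)=\prod_{a\in\rho}b(a)$. The \emph{weight} of $x=(d,U,m,\rho)$ is
\[
  w(x):=H^{r(x)}\,b(m)\,b(\rho).
\]
Thus $w(x+\tau)=w(x)b(\tau)$, and $w(\tilde x)=w(x)$ in Lemma \ref{lem_moves}.

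\begin{lem}\label{lem_small}
In Lemma \ref{lem_rec}, assume that $\|x\|\le S$ and $m+1<2B$. Then $q\ge n/2$ and $\sum_y|\gamma_y|\,w(y)\le\frac n4\,w(x)$.
\end{lem}
\begin{proof}
The bound on $q$ is clear. We estimate the terms of $\sum_y|\gamma_y|w(y)/w(x)$ using \eqref{eq_b}. An extra factor $H$ appears only when the marked cycle of $y$ has length $1$.

The first term of \eqref{eq_rec} contributes at most $BH/\beta=n^{0.991}$.

Next, $b(m+a)\le\kappa^{a-1}b(m+1)\le b(m+1)b(a)/A$. So the sum over $a$ contributes at most $|\rho|/A\le S/A=n^{0.999}$.

In the last sum, at most six terms have $t:=\min(i,m-i)\le3$. For these,
\[
  b(t)b(m-t)\le\beta^{t-1}\beta^{-(t+1)}b(m+1),
\]
so together they contribute at most $6H\beta^{-2}=6n^{0.89}$. For the other terms,
\[
  b(i)b(m-i)=A^2\kappa^{m-2}\le A\kappa^{-2}b(m+1),
\]
so together they contribute at most $2BA\kappa^{-2}=2n^{0.996}$. The total is $o(n)$.
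\end{proof}

\subsection{Large probes}

Beyond the range of Lemma \ref{lem_small} we use orthogonality.

\begin{lem}\label{lem_large}
If $\|x\|>S$, then $|F(x)|\le2^{-S}w(x)$.
\end{lem}
\begin{proof}
Write $r=r(x)$ and $s=s(x)$. Let $\sigma$ represent $x$, and let $c\le s/2$ be its number of nontrivial cycles. Then $w(x)\ge H^r\beta^{s-c}$.

If $s\le r/5$, then $r>5S/6$ and $w(x)\ge n^{0.01r}\ge2^S$. This suffices, because $|F(x)|\le1$.

Now let $s>r/5$, so that $s>S/6$. Let $\Gamma\cong\fS_s$ be the group of permutations of the letters moved by $\sigma$. Under $\Gamma$ we have $[\la]\cong\bigoplus_\alpha[\alpha]\otimes M_\alpha$ with $\dim M_\alpha=f^{\la/\alpha}$. Let $U_\alpha$ be the partial trace over $M_\alpha$ of the corresponding diagonal block of $U$. It is an operator on $[\alpha]$ of norm at most $f^{\la/\alpha}$, and $\tr(U\pi)=\sum_\alpha\tr_{[\alpha]}(U_\alpha\pi)$ for $\pi\in\Gamma$. Schur orthogonality and Lemma \ref{lem_skew} give
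\[
  \sum_{\pi\in\Gamma}\Bigl|\frac{\tr(U\pi)}{f^\la}\Bigr|^2
  =s!\sum_{\alpha}\frac{\tr(U_\alpha U_\alpha^*)}{f^\alpha(f^\la)^2}
  \le s!\sum_\alpha\Bigl(\frac{f^{\la/\alpha}}{f^\la}\Bigr)^2
  \le\Bigl(\frac{4eB^2}n\Bigr)^{2s}.
\]
The summand on the left is invariant under conjugation by $\Gamma\cap\fS_{n-d}$, a group of order at least $(s-1)!$. The centralizer of $\sigma$ in $\Gamma$ has order at most $2^ss^c$. So the orbit of $\sigma$ has at least $(s-1)!/(2^ss^c)\ge s^{s-c}/(4e)^s$ elements. Using $s\le2(s-c)$, we obtain
\[
  |F(x)|\le(36\,n^{0.002})^s\,s^{-(s-c)/2}
  \le\bigl(36^2\,n^{0.004}s^{-1/2}\bigr)^{s-c}
  \le\beta^{s-c}\bigl(3240\,n^{-0.006}\bigr)^{s-c}.
\]
Since $s-c\ge S/12$, the last factor is at most $2^{-S}$.
\end{proof}

\begin{cor}\label{cor_char}
Every probe satisfies $|F(x)|\le w(x)$.
\end{cor}
\begin{proof}
Induct on $h(x)$. By Lemma \ref{lem_large} we may assume $\|x\|\le S$. If $h(x)=0$, then $w(x)\ge1$. Otherwise, if the marked cycle has length $1$ or length at least $2B$, apply Lemma \ref{lem_moves}. In the remaining case, apply Lemmas \ref{lem_rec} and \ref{lem_small}.
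\end{proof}

\subsection{Symmetrizing one letter at a time}

Fix any $\theta\vdash n$, and for $0\le j\le n$ put
\[
  Z_j:=\sum_{\tau\in\fS_j}\widehat\chi_\la(\tau)\widehat\chi_\mu(\tau)\widehat\chi_\nu(\tau)\widehat\chi_\theta(\tau).
\]
Then $Z_0=1$, and $Z_n$ is the number $Z$ of Theorem \ref{thm_window}. Note that $Z_j$ is the normalized trace of $\Pi_j=\sum_{\tau\in\fS_j}\tau$ on $[\la]\otimes[\mu]\otimes[\nu]\otimes[\theta]$. The operator $\Pi_j$ is a positive multiple of an orthogonal projection.

Let $x_1,x_2,x_3$ be probes for $\la,\mu,\nu$ with $\|x_i\|\le n-j$, and let $\pi$ be a cycle type with $|\pi|\le n-j$. Define
\[
  \Psi_j(x_1,x_2,x_3;\pi):=\sum_{\tau\in\fS_j}F(x_1+\tau)F(x_2+\tau)F(x_3+\tau)\,\widehat\chi_\theta(\pi+\tau).
\]

\begin{prop}\label{prop_ind}
For $0\le j\le n$ the following hold.
\begin{enumerate}
\item If $j\ge1$, then $|Z_j-Z_{j-1}|\le3n^{-0.2}Z_{j-1}$.
\item For all arguments as above, $|\Psi_j(x_1,x_2,x_3;\pi)|\le w(x_1)w(x_2)w(x_3)\,Z_j$.
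\end{enumerate}
\end{prop}
\begin{proof}
Assume both statements for all indices less than $j$.

\medskip\noindent\emph{Proof of (1).} Let $o$ denote the probe $(0,1,1,\varnothing)$, for any of the three partitions. Sorting the permutations $\tau$ by the cycle through $j$ gives
\[
  Z_j=Z_{j-1}+\sum_{k=2}^j(j-1)_{k-1}\,\Psi_{j-k}(o+k,o+k,o+k;\varnothing+k).
\]
By induction, the value of $\Psi_{j-k}$ here is at most $b(k)^3Z_{j-k}\le b(k)^3\,2^{k-1}Z_{j-1}$ in absolute value. Now \eqref{eq_sum} gives (1). Consequently
\begin{equation}\label{eq_Z}
  e^{-4n^{0.8}}\le Z_j\le e^{3n^{0.8}},\qquad Z_{j-k}\le2^kZ_j\quad(0\le k\le j).
\end{equation}
The same sorting, applied to the nondecreasing sequence $Y_j=\sum_{\tau\in\fS_j}b(\tau)^3$, gives $Y_j\le(1+3n^{-0.2})Y_{j-1}$. Hence $Y_j\le e^{3n^{0.8}}$.

\medskip\noindent\emph{Proof of (2).} Write $W=w(x_1)w(x_2)w(x_3)$, and induct on $h(x_1)+h(x_2)+h(x_3)$.

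First suppose that $\|x_i\|>S$ for some $i$. In each summand of $\Psi_j$, apply Lemma \ref{lem_large} to $x_i+\tau$ and Corollary \ref{cor_char} to the other two probes. Since $S=n^{0.82}$, we get
\[
  |\Psi_j|\le2^{-S}WY_j\le We^{-4n^{0.8}}\le WZ_j .
\]
So assume that all $\|x_i\|\le S$.

Next suppose that all $h(x_i)=0$. Then $\Psi_j$ is the normalized trace of $C\,\Pi_j$, where $C=U_1\otimes U_2\otimes U_3\otimes\sigma$ and $\sigma$ is a permutation of type $\pi$ fixing $1,\dots,j$. As $C$ has norm at most $1$ and $\Pi_j$ is positive semidefinite, $|\Psi_j|\le Z_j\le WZ_j$.

By symmetry we may now assume $h(x_1)>0$. Lemma \ref{lem_moves} and the inner induction dispose of marked cycles of length $1$ or at least $2B$. Thus $x_1=[m+1;\rho]$ with $2\le m+1<2B$. Let $q$, $y$ and $\gamma_y$ be the data of Lemma \ref{lem_rec} for $x_1$. For $\tau\in\fS_j$, that lemma applied to $x_1+\tau$ reads
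\[
  (q-|\tau|)F(x_1+\tau)=\sum_y\gamma_yF(y+\tau)-\sum_{k\in\tau}k\,F\bigl([m+k;\rho]+(\tau-k)\bigr).
\]
Write $|\tau|=\sum_{k\in\tau}k$ and move this term to the right. Multiply by the other three factors in $\Psi_j$, and sum over $\tau$. A permutation in $\fS_j$ with a chosen letter on a $k$-cycle amounts to one of $(j)_k$ sequences of distinct letters, together with a permutation of the other $j-k$ letters. Therefore
\begin{align*}
  q\,\Psi_j(x_1,x_2,x_3;\pi)={}&\sum_y\gamma_y\Psi_j(y,x_2,x_3;\pi)\\
  &+\sum_{k=2}^j(j)_k\,\Psi_{j-k}(x_1+k,\,x_2+k,\,x_3+k;\,\pi+k)\\
  &-\sum_{k=2}^j(j)_k\,\Psi_{j-k}([m+k;\rho],\,x_2+k,\,x_3+k;\,\pi+k).
\end{align*}
All arguments on the right satisfy the size conditions in the definition of $\Psi$.

By the inner induction and Lemma \ref{lem_small}, the first sum has absolute value at most $\frac n4WZ_j$. In the other two sums, \eqref{eq_b} shows that the product of the three weights is at most $\kappa^{3(k-1)}W$. By the outer induction, \eqref{eq_Z} and \eqref{eq_sum}, these two sums together contribute at most
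\[
  2\sum_{k\ge2}n^k\kappa^{3(k-1)}\,2^k\,WZ_j
  =4n\,WZ_j\sum_{k\ge2}(2n\kappa^3)^{k-1}\le\frac n4WZ_j .
\]
Since $q\ge n/2$, statement (2) follows.
\end{proof}

Theorem \ref{thm_window} is \eqref{eq_Z} for $j=n$. For its last assertion, take $[\theta]$ to be the trivial representation.

\section{The proof of the general case}\label{sec_general}

When $n$ is much larger than $L^2$, the diagrams in $P(n,L)$ are too long for Theorem \ref{thm_window}. We cut them into pieces to which it applies, and reassemble the pieces in the branching algebra.

\subsection{Two sorting lemmas}

A \emph{run} in a list is a block of consecutive terms.

\begin{lem}\label{lem_order}
Finitely many real numbers in $[-D,D]$ with sum zero can be listed so that every run has sum in $[-2D,2D]$.
\end{lem}
\begin{proof}
Whenever the partial sum is nonzero, choose the next term to have the opposite sign. All partial sums then lie in $[-D,D]$.
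\end{proof}

For $\la,\mu\in P(n,L)$, an \emph{atom} is a nonempty set of at most $2L$ columns of $\la$ and $\mu$ that takes the same number of boxes from each diagram. This common number is the \emph{size} of the atom. It is at most $2L^2$.

\begin{lem}\label{lem_atom}
The columns of $\la$ and $\mu$ can be partitioned into atoms.
\end{lem}
\begin{proof}
List the columns, always drawing from the diagram that has so far supplied fewer boxes, and from $\la$ in case of a tie. The difference of the two running totals begins and ends at $0$, and stays in $\{1-L,\dots,L\}$. Hence a value is repeated within the first $2L$ steps. The run between the repetitions is an atom. Remove it and repeat.
\end{proof}

\subsection{Cutting the diagrams}

\begin{proof}[Proof of Theorem \ref{thm_long}]
Put $M=L^{2.001}$ and $u=L^{0.9999}$. If $n<M$, then $n/u\le n^{0.501}$ and $L\le\sqrt n$, so Theorem \ref{thm_window} applies directly. Assume $n\ge M$.

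Partition the columns of $\la$ and $\mu$ into atoms. Suppose that the $i$-th atom has $c_i$ columns and size $a_i$, and let $t=(\la_1+\mu_1)/n\le2/u$. The numbers $c_i-ta_i$ have sum zero and absolute value at most $4L^2/u$. List the atoms according to Lemma \ref{lem_order}.

Since $2L^2\le M$, the list can be cut into runs whose total sizes $n_1,\dots,n_q$ lie in $[M,3M]$. Each run contains at most $3Mt+8L^2/u\le14M/u$ columns. The runs define diagrams $\la^{(i)},\mu^{(i)}\vdash n_i$.

If $\nu=\mu$, put $\nu^{(i)}=\mu^{(i)}$. Otherwise $\nu$ has at least $n/L^{1.0001}\ge nL/M\ge qL$ columns of height one. Set $qL$ of them aside. The other columns of $\nu$ have mean height $\bar a\ge u$, because discarding columns of height one does not lower the mean. To such a column of height $a$ attach the number $1-a/\bar a$, which lies in $[-L/u,L/u]$. List these columns according to Lemma \ref{lem_order}.

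For $1\le i\le q$, cut this list after the longest initial segment having at most $\sum_{k\le i}(n_k-L)$ boxes. The last cut falls at the end of the list. The $i$-th run has between $n_i-2L$ and $n_i$ boxes, and so it has at most $(3M+2L)/u$ columns. The deficits add up to exactly $qL$. Filling them with the columns set aside, we obtain diagrams $\nu^{(i)}\vdash n_i$ with at most $14M/u$ columns.

In both cases, every piece has at most $L$ rows and at most $14M/u=14L^{1.0011}$ columns. For large $L$ both numbers are less than $L^{1.0025}\le n_i^{0.501}$, and $n_i\ge n_0$. Theorem \ref{thm_window} gives $g(\la^{(i)},\mu^{(i)},\nu^{(i)})>0$ for every $i$. Proposition \ref{prop_branch} finishes the proof.
\end{proof}

\subsection{Random diagrams}

It remains to see that a typical triple satisfies the hypotheses of one of the two theorems.

\begin{lem}\label{lem_random}
Let $\la$ be uniformly distributed on $P(n,L)$.
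\begin{enumerate}
\item For each integer $1\le K\le L$, we have $\bbE\,\la_1\le(n/K+K)(1+\log L)$.
\item For each integer $0\le i\le n/2$, we have $\Pr(\la_1-\la_2=i)\le4L/n$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $p(n)=|P(n,L)|$, with $p(n)=0$ for $n<0$. Let $m_a$ be the number of columns of height $a\le L$, so that $m_1=\la_1-\la_2$. Deleting columns shows that $\Pr(m_a\ge j)=v_{aj}$, where $v_i=p(n-i)/p(n)$. The sequence $v_i$ is nonincreasing, and $v_0=1$. Since $\bbE\,m_a=\sum_{j\ge1}v_{aj}$, it follows that
\[
  \bbE\,m_1-a\le a\,\bbE\,m_a\le\bbE\,m_1 .
\]
The left inequality gives $n=\sum_aa\,\bbE\,m_a\ge K(\bbE\,m_1-K)$. The right inequality gives $\bbE\,\la_1=\sum_a\bbE\,m_a\le(1+\log L)\,\bbE\,m_1$. This proves (1).

Let $p^\circ(n)$ count the elements of $P(n,L)$ with $m_1=0$. Given one of them, choose $2\le a\le L$, then $1\le j\le m_a$, then $t\in\{0,\dots,a-1\}$ with $t\ne1$. There are $\sum_a(a-1)m_a\ge n/2$ choices. Replace $j$ columns of height $a$ by one column of height $t$ and $ja-t$ columns of height one.

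The resulting diagram and $a$ together determine $j$ and $t$, and hence the original diagram. Thus $p^\circ(n)\,n/2\le L\,p(n)$. Applying this with $n-i$ in place of $n$, we find
\[
  \Pr(m_1=i)=\frac{p^\circ(n-i)}{p(n)}\le\frac{2L}{n-i}\le\frac{4L}n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
There are three ranges.

Suppose $L\ge n^{0.501}$. Erd\H{o}s and Lehner \cite{EL} proved that almost all partitions of $n$ have $O(\sqrt n\log n)$ rows, and by conjugation the same holds for columns. These partitions lie in $P(n,L)$, so they make up almost all of it. Apply Theorem \ref{thm_window}.

Suppose $\sqrt n<L<n^{0.501}$. Lemma \ref{lem_random}(1) with $K=\lceil\sqrt n\,\rceil$ gives $\bbE\,\la_1=O(\sqrt n\log n)$. By Markov's inequality, Theorem \ref{thm_window} again applies to almost all triples.

Suppose $L\le\sqrt n$. Lemma \ref{lem_random}(1) with $K=L$ gives
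\[
  \Pr\bigl(\la_1>n/L^{0.9999}\bigr)\le2(1+\log L)\,L^{-0.0001},
\]
and likewise for $\mu$ and $\nu$. Lemma \ref{lem_random}(2) gives
\[
  \Pr\bigl(\nu_1-\nu_2<n/L^{1.0001}\bigr)\le8L^{-0.0001}.
\]
Both bounds tend to $0$, so Theorem \ref{thm_long} applies to almost all triples.
\end{proof}

\begin{rem}
It is necessary that $L$ grow. Murnaghan's inequality $n-\nu_1\le(n-\la_1)+(n-\mu_1)$ holds whenever $g(\la,\mu,\nu)>0$. For fixed $L\ge2$ it fails on a positive proportion of $P(n,L)^3$ as $n\to\infty$.
\end{rem}

\section{The case of three equal rectangles}\label{sec_equal}

Write $m\times\delta$ for the diagram with $m$ rows of length $\delta$. Pak and Panova \cite{PP} conjectured that $g(k\times k,k\times k,k\times k)=\sqrt{n!}\,e^{-O(n)}$, where $n=k^2$. This is the case $C=1$ of the following.

\begin{cor}
Fix $C\ge1$, and let $n$ be sufficiently large. If $\la,\mu,\nu\vdash n$ have at most $C\sqrt n$ rows and columns, then
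\[
  \sqrt{n!}\,\bigl(2C\sqrt e\,\bigr)^{-3n}e^{-4n^{0.8}}\le g(\la,\mu,\nu)\le\sqrt{n!}.
\]
\end{cor}
\begin{proof}
Every hook has length at most $2C\sqrt n$. The hook length formula therefore gives $f^\la\ge\sqrt{n!}\,(2C\sqrt e)^{-n}$, and similarly for $\mu$ and $\nu$. The lower bound now follows from Theorem \ref{thm_window}. For the upper bound, let $f^\nu$ be the largest of the three dimensions. Then $g(\la,\mu,\nu)\le f^\la f^\mu/f^\nu\le f^\la\le\sqrt{n!}$.
\end{proof}

The number $g(m\times\delta,m\times\delta,m\times\delta)$ is the dimension of the space of $\SL_m^3$-invariant polynomials of degree $m\delta$ on $\bbC^m\otimes\bbC^m\otimes\bbC^m$. B\"urgisser and Ikenmeyer \cite{BI} asked for which $\delta$ it is positive; see also \cite{AY}. We do not answer this completely, but we confine the gaps to a short initial segment.

\begin{cor}
For all sufficiently large $m$, and every integer $\delta\ge m^{0.997}$, there is a nonzero $\SL_m^3$-invariant of degree $m\delta$ on $\bbC^m\otimes\bbC^m\otimes\bbC^m$.
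\end{cor}
\begin{proof}
If $\delta\le m$, then $m\le(m\delta)^{0.501}$ and Theorem \ref{thm_window} applies. If $\delta>m$, use Theorem \ref{thm_long} with $L=m$.
\end{proof}

\section{A view from the covering problem}\label{sec_view}

A representation of $\fS_n$ is said to \emph{cover} if it contains every irrep. The tensor cube of the staircase covers by a theorem of Harman and Ryba \cite{HR}, and its square covers by \cite{OAI1}. For independent random factors, Sellke \cite{Se} proved that some constant number suffices. Theorem \ref{thm_window} identifies the least such number.

\begin{cor}
If $\la,\mu,\nu$ are independent uniformly random partitions of $n$, then $[\la]\otimes[\mu]\otimes[\nu]$ covers with probability tending to $1$. The probability that $[\la]\otimes[\mu]$ covers tends to $0$.
\end{cor}
\begin{proof}
The first statement follows from Theorem \ref{thm_window} and \cite{EL}. For the second, $[\la]\otimes[\mu]$ contains the trivial representation only when $\la=\mu$.
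\end{proof}

We have not optimized the exponents, and the constants $n_0$ and $L_0$ given by the proofs are very large. The exponent $0.501$ in Theorem \ref{thm_window} cannot be raised beyond $2/3$. Indeed, $g(a\times b,\,b\times a,\,b\times a)=0$ when $a>b^2$, since the number of rows of one diagram cannot exceed the product of the numbers of rows of the other two. Whether every exponent less than $2/3$ is admissible remains open.

\begin{thebibliography}{OAI2}

\bibitem[AY]{AY} A. Amanov and D. Yeliussizov, \emph{Fundamental invariants of tensors, Latin hypercubes, and rectangular Kronecker coefficients}, Int. Math. Res. Not. (2023).

\bibitem[BB]{BB} C. Bessenrodt and C. Behns, \emph{On the Durfee size of Kronecker products of characters of the symmetric group and its double covers}, J. Algebra 280 (2004).

\bibitem[Bi]{Bi} P. Biane, \emph{Representations of symmetric groups and free probability}, Adv. Math. 138 (1998).

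\bibitem[BI]{BI} P. B\"urgisser and C. Ikenmeyer, \emph{Fundamental invariants of orbit closures}, J. Algebra 477 (2017).

\bibitem[CHM]{CHM} M. Christandl, A. Harrow and G. Mitchison, \emph{Nonzero Kronecker coefficients and what they tell us about spectra}, Comm. Math. Phys. 270 (2007).

\bibitem[EL]{EL} P. Erd\H{o}s and J. Lehner, \emph{The distribution of the number of summands in the partitions of a positive integer}, Duke Math. J. 8 (1941).

\bibitem[FS]{FS} V. F\'eray and P. \'Sniady, \emph{Asymptotics of characters of symmetric groups related to Stanley character formula}, Ann. of Math. 173 (2011).

\bibitem[HR]{HR} N. Harman and C. Ryba, \emph{A tensor-cube version of the Saxl conjecture}, Algebr. Comb. 6 (2023).

\bibitem[IMW]{IMW} C. Ikenmeyer, K. Mulmuley and M. Walter, \emph{On vanishing of Kronecker coefficients}, Comput. Complexity 26 (2017).

\bibitem[IP]{IP} C. Ikenmeyer and G. Panova, \emph{Rectangular Kronecker coefficients and plethysms in geometric complexity theory}, Adv. Math. 319 (2017).

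\bibitem[LW]{LW} H. Lhou and J. F. Willenbring, \emph{Lowest $\mathfrak{sl}(2)$-types in $\mathfrak{sl}(n)$-representations with respect to a principal embedding}, arXiv:1603.04935.

\bibitem[LS]{LS} S. Luo and M. Sellke, \emph{The Saxl conjecture for fourth powers via the semigroup property}, J. Algebraic Combin. 45 (2017).

\bibitem[OO]{OO} A. Okounkov and G. Olshanski, \emph{Shifted Schur functions}, St. Petersburg Math. J. 9 (1998).

\bibitem[OV]{OV} A. Okounkov and A. Vershik, \emph{A new approach to representation theory of symmetric groups}, Selecta Math. 2 (1996).

\bibitem[OAI1]{OAI1} OpenAI, \emph{A cyclic polytabloid proof of Saxl's conjecture}, preprint (2026), github.com/openai/math.

\bibitem[OAI2]{OAI2} OpenAI, \emph{Universal tensor squares for symmetric groups}, preprint (2026), github.com/openai/math.

\bibitem[PP]{PP} I. Pak and G. Panova, \emph{Durfee squares, symmetric partitions and bounds on Kronecker coefficients}, J. Algebra 629 (2023).

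\bibitem[PPV]{PPV} I. Pak, G. Panova and E. Vallejo, \emph{Kronecker products, characters, partitions, and the tensor square conjectures}, Adv. Math. 288 (2016).

\bibitem[PPY]{PPY} I. Pak, G. Panova and D. Yeliussizov, \emph{On the largest Kronecker and Littlewood--Richardson coefficients}, J. Combin. Theory Ser. A 165 (2019).

\bibitem[SS]{SS} A. Scott and A. Sokal, \emph{The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma}, J. Stat. Phys. 118 (2005).

\bibitem[Se]{Se} M. Sellke, \emph{Covering $\mathrm{Irrep}(S_n)$ with tensor products and powers}, Math. Ann. 388 (2024).

\bibitem[Sl]{Sl} Z. Slonim, \emph{The Saxl conjecture}, arXiv:2612.02906.

\end{thebibliography}

\end{document}
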